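# Local universality and the largest eigenvalue in the single ring theorem by the Euler characteristic method

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a real or complex $n\times n$ matrix with prescribed singular values and Haar distributed singular vectors. We prove that its eigenvalues in an annulus of width $o(n^{-2/5})$, in the bulk or at the outer edge, are close in total variation to those of a Ginibre matrix. This yields the universality of the local correlation functions in the single ring theorem and the Gumbel law for the spectral radius.

*Keywords:* Euler characteristic method, Ginibre ensemble, single ring theorem, spectral radius.

*2020 MSC:* 60B20, 15B52.

## 1. Introduction

Let $U$ and $V$ be independent Haar distributed matrices in the orthogonal group $O(n)$ (the case $\beta=1$) or in the unitary group $U(n)$ (the case $\beta=2$). The single ring model is the random matrix
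$$A=UTV,\qquad T=\mathrm{diag}(s_1,\ldots,s_n),\quad 0\le s_j\le K .$$
Here, the $s_j$ are deterministic and may depend on $n$, and $K$ is fixed. We assume that their empirical distribution converges weakly to a measure $\mu$ which is not a point mass.

The single ring theorem states that the eigenvalues of $A$ fill the annulus with radii
$$r_-=\Bigl(\int s^{-2}d\mu\Bigr)^{-1/2},\qquad r_+=\Bigl(\int s^{2}d\mu\Bigr)^{1/2},$$
with the density found by Haagerup and Larsen [18]. It was predicted by Feinberg and Zee [14] and proved under technical hypotheses by Guionnet, Krishnapur and Zeitouni [16] (see also [30]). Benaych-Georges [4] gave a local version, and Bao, Erdős and Schnelli [2] reached all scales above the eigenvalue spacing $n^{-1/2}$ in the bulk. Guionnet and Zeitouni [17] proved the convergence of the support. Benaych-Georges [3] showed that the spectral radius exceeds its predicted value by at most $O(n^{-1/6}\log n)$.

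These results leave open the behavior at the scale of the spacing and the limit law of the spectral radius. The expected answer is that both agree with those of a Ginibre matrix, that is, a matrix of independent real or complex standard Gaussian variables. For matrices with independent entries, such universality is known at the edge [8], in the bulk [12, 23], and for the extreme eigenvalues [10]. For invariant matrices, it is known in exactly solvable cases such as truncations and products (see, e.g., [19, 22]). For general $T$ and $\beta=2$, the mean density was computed and analyzed in [33, 5], and Kieburg and Kösters [20] related the joint laws of the eigenvalues and the singular values. To our knowledge, neither local universality nor the limit law of the spectral radius has been established for general $T$, for either value of $\beta$.

In this paper, we settle both questions. In the real case, we use the idea of the Euler characteristic method as applied to Wishart matrices by Takayama, Jiu, Kuriki and Zhang [32]. They count the singular vectors beyond a given level with the signs of their Jacobians, so that the count collapses to an alternating sum. We count in this way the real eigenvectors of a non-symmetric matrix, regarded as fixed points in the projective space. The alternating sum allows us to lower the dimension by one with almost no change to the law of the eigenvalues in a given annulus. After many such steps, only a short piece of the diagonal of the QR decomposition matters, and this piece is nearly Gaussian.

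To state the result, set $\bar r_n=(n^{-1}\sum_j s_j^2)^{1/2}$ and
$$g(t)=\sum_{j=1}^n\frac{s_j^2}{1+ts_j^2},\qquad \kappa(t)=t\,g(t),\qquad t\ge0 .$$
The ratio $g/(n-\kappa)$ is the mean of the $s_j^2$ with weights $(1+ts_j^2)^{-1}$. Its derivative is minus the weighted covariance of $s_j^2$ and $s_j^2/(1+ts_j^2)$. Hence, its analogue for $\mu$ has a negative derivative, and it decreases from $r_+^2$ to $r_-^2$.

Fix radii $r_n\le\bar r_n$ with $\lim r_n>r_-$. For large $n$, define $t_n$, $k$ and $N$ by
$$\frac{g(t_n)}{n-\kappa(t_n)}=r_n^2,\qquad k=\kappa(t_n),\qquad \frac1N=-\frac1{\kappa'(t_n)}\,\frac{d}{dt}\log\frac{g(t)}{n-\kappa(t)}\Big|_{t=t_n}.\tag{1}$$
Then $t_n$ has a finite limit, and $N/n$ has a positive finite limit. In the Haagerup–Larsen law, $k$ is the predicted number of eigenvalues outside the circle $|z|=r_n$, and $N/(\pi r_n^2)$ is their predicted density on it.

Let $G$ be the Ginibre matrix of size $\lceil k+N\rceil$ with the same $\beta$ and $\mathrm E|G_{ij}|^2=1$. Let $\Omega=\{z: -\eta<\log|z|<\eta\}$. If $r_n=\bar r_n$, we may take $\Omega=\{z:\log|z|>-\eta\}$ instead. For a function $\varphi$ of finite point configurations in $\Omega$, we write $\varphi(M)$ for its value at the eigenvalues of $M$ in $\Omega$.

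**Theorem 1.** *For any $\varepsilon,D>0$, there is a constant $C$ such that, for all large $n$, all $\eta\in[n^{-1/2+\varepsilon},n^{-2/5}]$ and all bounded measurable $\varphi$,*
$$\bigl|\mathrm E\varphi(A/r_n)-\mathrm E\varphi(G/\sqrt N)\bigr|\le Cn\eta^{5/2}\bigl\{\mathrm E\,\varphi(G/\sqrt N)^2\bigr\}^{1/2}+Cn^{-D}\sup|\varphi| .\tag{2}$$
*In particular, the total variation distance between the two point processes in $\Omega$ tends to zero whenever $\eta=o(n^{-2/5})$.*

**Corollary 1.** *Let $f$ be bounded and measurable with compact support in $\mathbb C^l$, and let $|\omega|=1$. Set $\zeta_j=\sqrt N(\lambda_j(A)/r_n-\omega)$ and $\zeta'_j=\lambda_j(G)-\sqrt N\omega$, where $\lambda_j$ denotes the eigenvalues. For every $\varepsilon>0$, uniformly in $\omega$,*
$$\mathrm E\sum f(\zeta_{j_1},\ldots,\zeta_{j_l})=\mathrm E\sum f(\zeta'_{j_1},\ldots,\zeta'_{j_l})+O(n^{-1/4+\varepsilon}),$$
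*where the sums run over distinct indices.*

Thus, the scaling limits of the Ginibre ensembles [15, 6] hold for $A$, in the bulk and at the edge, on and off the real axis.

**Corollary 2.** *Let $r_n=\bar r_n$, so that $1/N=\sum s_j^4/(\sum s_j^2)^2-1/n$. With $\gamma=\log(N/2\pi)-2\log\log N$, we have*
$$\Pr\Bigl(\max_j\frac{|\lambda_j(A)|}{\bar r_n}\le1+\sqrt{\frac{\gamma}{4N}}+\frac{x}{\sqrt{4\gamma N}}\Bigr)\to\exp\Bigl(-\frac\beta2e^{-x}\Bigr).$$
*The same holds for $\max_j\mathrm{Re}\,\lambda_j(A)$ with $\gamma=\{\log N-5\log\log N-\log(2\pi^4)\}/2$. If $\beta=1$ and $\lambda_{\mathbb R}$ is the largest real eigenvalue of $A$, then $\sqrt N(\lambda_{\mathbb R}/\bar r_n-1)$ has the limit law found for the real Ginibre ensemble in [29, 27].*

If the $s_j$ are bounded away from zero, these results applied to $A^{-1}$ describe the inner edge as well.

In Section 2, we express the law of the eigenvalues through the QR decomposition and localize it by the Euler characteristic identity. Section 3 contains the computation for $2\times2$ matrices on which the real case rests. In Section 4, we study the triangular factor for large $n$, prove the results above, and give examples. A local limit theorem is proved in Appendix A.

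## 2. Expectation of a function of the eigenvalues

Let $M$ be an $n\times n$ random matrix with a density $p(M)$ that is *bi-invariant*, that is, invariant under left and right multiplication by orthogonal (or unitary) matrices. Let $M=QR$ be its QR decomposition with $R_{ii}>0$, and set $x_i=\log R_{ii}$. The Jacobian of this decomposition is a constant times $\prod R_{ii}^{\beta(n-i+1)-1}$. Hence, $x$ has the density
$$\exp\Bigl\{\beta\sum_i(n-i)x_i\Bigr\}H(x),\qquad H(x)\propto e^{\beta\sum x_i}\int p\bigl(\mathrm{diag}(e^{x_i})+E\bigr)\,dE,\tag{3}$$
where $E$ runs over the strictly upper triangular matrices.

The function $H$ is symmetric, as is classical for the Harish-Chandra transform. Indeed, integrate over all entries of $E$ except the $(i,i+1)$ entry. The result is a bi-invariant function of a $2\times2$ triangular block, and exchanging the diagonal entries of this block preserves its singular values.

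We call a random vector *admissible* if its density has the form (3) with some symmetric $H$. If $x$ is admissible, so are $(x_2,\ldots,x_n)$ and $(-x_n,\ldots,-x_1)$. Moreover, $x_i$ is stochastically decreasing in $i$, because putting $x_i,x_{i+1}$ in decreasing order does not decrease the density.

Let $y\in\mathbb R^n$ have distinct coordinates, and write $y\setminus a$ for $y$ with $y_a$ deleted. Set
$$Z(y)=\sum_{w\in S_n}\exp\Bigl\{\beta\sum_i(n-i)y_{w(i)}\Bigr\},\qquad \pi_a=\frac{e^{\beta(n-1)y_a}Z(y\setminus a)}{Z(y)} .$$
Given that an admissible $x$ is a permutation of $y$, the probability of $x_1=y_a$ is $\pi_a$.

We now define a positive measure $\nu_y$ on configurations $\lambda$ of $n$ points in $\mathbb C$. Let $\Delta(\lambda)=\prod_{a<b}(\lambda_a-\lambda_b)$.

For $\beta=2$, we take $\lambda_a=e^{y_a+\mathrm i\theta_a}$ with weight $|\Delta(\lambda)|^2\prod d\theta_a/2\pi$.

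For $\beta=1$, we sum over all partial matchings of $\{1,\ldots,n\}$, with the following rules.

1. An unmatched index $a$ gives the point $\lambda_a=\pm e^{y_a}$, with weight $1/2$ for each sign.
2. A matched pair $\{a,b\}$ gives the points $e^{u\pm\mathrm i\theta}$, $0<\theta<\pi$, with weight $P_d(\theta)\,d\theta/2\pi$. Here, $u=(y_a+y_b)/2$, $d=|y_a-y_b|/2$ and
$$P_d(\theta)=\frac{\sin\theta\,\cosh d}{\sin^2\theta+\sinh^2d}=2\sum_{\ell=1,3,5,\ldots}e^{-\ell d}\sin\ell\theta .\tag{4}$$
3. The product of these weights is multiplied by $|\Delta(\lambda)|$.

We write $\Pi_y=\nu_y/Z(y)$.

**Lemma 1.** *(i) $\Pi_y$ is a probability measure.*

*(ii) Let $n\ge2$. If $|\varphi|\le1$ and $\varphi$ depends only on the points with $\log|z|\le\tau$, then*
$$\Bigl|\Pi_y(\varphi)-\sum_a\pi_a\Pi_{y\setminus a}(\varphi)\Bigr|\le2n^3\sqrt\alpha,\qquad\alpha=\sum_{a:\,y_a\le\tau}\pi_a .$$

**Proof.** First, let $\beta=1$. Claim (i) is clear for $n\le1$, and we assume it in dimensions below $n$. Lagrange interpolation gives
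$$\sum_a\frac1{J_a}=1,\qquad J_a=\prod_{b\ne a}\Bigl(1-\frac{\lambda_b}{\lambda_a}\Bigr).\tag{5}$$
For a real number $\xi\neq0$, let $\sigma(\xi)=(-1)^j$, where $j$ is the number of real points of the configuration that have the sign of $\xi$ and a larger modulus. For real $\lambda_a$, we have $\sigma(\lambda_a)=\mathrm{sgn}\,J_a$. This is the index of the corresponding eigenvector as a fixed point in the projective space. Since $\frac12(-1)^j+\sum_{i=1}^j(-1)^{i-1}=\frac12$, we obtain the Euler characteristic identity
$$\frac{\sigma(\xi)+\sigma(-\xi)}2+\sum_{\lambda_b\in\mathbb R,\ |\lambda_b|>\xi}\sigma(\lambda_b)=1,\qquad\xi>0 .\tag{6}$$

Insert (5) into $\nu_y(\varphi)$, keeping the two terms of each conjugate pair together. This gives
$$\nu_y(\varphi)=\sum_a\Bigl(I_a+\sum_{b:\,y_b>y_a}I_{ab}\Bigr),$$
where $I_a$ is the contribution of an unmatched index $a$, and $I_{ab}$ is that of a matched pair $\{a,b\}$. Explicitly,
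$$I_a=\frac{e^{(n-1)y_a}}2\sum_{\xi=\pm e^{y_a}}\int\varphi(\lambda\cup\{\xi\})\,\sigma(\xi)\,\nu_{y\setminus a}(d\lambda),$$
$$I_{ab}=\frac1\pi\int\!\!\int_0^\pi\varphi(\lambda\cup\{z,\bar z\})\,\mathrm{Im}\bigl[z^{n-1}\chi(\bar z)\bigr]P_d(\theta)\,d\theta\;\nu_{y\setminus\{a,b\}}(d\lambda).$$
Here, $z=e^{u+\mathrm i\theta}$, and $\chi(z)=\sum_jc_jz^j$ is the monic real polynomial whose zeros are the remaining $n-2$ points. For the second formula, note that the pair contributes the factor $2\,\mathrm{Im}z\,|\chi(z)|^2$ to $|\Delta|$, and that $1/J_a+1/J_b=\mathrm{Im}[z^{n-1}/\chi(z)]/\mathrm{Im}z$.

*Terms with $y_a>\tau$.* In this case, $\varphi$ ignores the points $z,\bar z,\pm e^{y_a},\pm e^{y_b}$. By (4), with $y_a=u-d$ and $y_b=u+d$, we have
$$\frac1\pi\int_0^\pi\mathrm{Im}\bigl[z^{n-1}\chi(\bar z)\bigr]P_d(\theta)\,d\theta=e^{(n-1)y_a}\sum_{j\equiv n\ (2)}c_je^{jy_b}=\frac{e^{(n-1)y_a}}2\sum_{\xi=\pm e^{y_b}}\sigma(\xi)|\chi(\xi)| .$$
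Therefore, $I_{ab}$ is $e^{(n-1)y_a}$ times the integral of $\varphi\,\sigma(\lambda_b)$ over the part of $\nu_{y\setminus a}$ in which $b$ is unmatched. It follows from (6) that
$$I_a+\sum_{b:\,y_b>y_a}I_{ab}=e^{(n-1)y_a}\nu_{y\setminus a}(\varphi).\tag{7}$$
Taking $\varphi=1$ and $\tau<\min y_a$, we obtain (i).

*Terms with $y_a\le\tau$.* The sum of the $|I_a|$ is at most $\alpha Z(y)$. To treat a pair, set $\|\chi\|=\max_j|c_j|e^{ju}$. Since $|\sin\ell\theta|\le\ell\sin\theta$ and $\int_0^\pi\sin\theta\,P_d\,d\theta=\pi e^{-d}$, we have
$$|I_{ab}|\le n^2e^{(n-1)u-d}\,\nu_{y\setminus\{a,b\}}(\|\chi\|).\tag{8}$$
On the other hand, $P_d\ge e^{-d}\sin\theta$. By Parseval's identity, the weight that $\nu_y$ gives to the pair, for fixed remaining points, satisfies
$$\frac{e^u}\pi\int_0^\pi\sin\theta\,|\chi(z)|^2P_d\,d\theta\ge\frac{e^{u-d}}4\sum_j\bigl|c_je^{ju}-c_{j-2}e^{(j-2)u}\bigr|^2\ge\frac{e^{u-d}}{4n}\|\chi\|^2 .$$
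A matching has at most $n/2$ pairs. Summing over all pairs and using (i), we obtain
$$\sum_{\{a,b\}}e^{u-d}\,\nu_{y\setminus\{a,b\}}(\|\chi\|^2)\le2n^2Z(y).$$
Since $(2n-3)u-d=(n-1)y_a+(n-2)y_b$, we also have
$$\sum_{y_a\le\tau,\ y_b>y_a}e^{(2n-3)u-d}Z(y\setminus\{a,b\})\le\alpha Z(y).$$
By (8) and the Cauchy–Schwarz inequality, the sum of the $|I_{ab}|$ with $y_a\le\tau$ is at most $\sqrt{2\alpha}\,n^3Z(y)$. Together with (7), this bounds the left side of (ii) by $2\alpha+\sqrt{2\alpha}\,n^3\le2n^3\sqrt\alpha$.

Next, let $\beta=2$. Claim (i) follows from the orthogonality of the monomials. Let $x$ be a random permutation of $y$ with weight $\exp\{2\sum(n-i)x_i\}$, and let $S=\{i:x_i\le\tau\}$. Apply the Laplace expansion to $\Delta$ along the points with $\log|z|\le\tau$, and integrate over the other angles. The cross terms vanish. Hence, under $\Pi_y$, these points have the law of $(z_i=e^{x_i+\mathrm i\theta_i})_{i\in S}$, where the conditional density of the angles given $x$ is proportional to $|\det(z_i^{n-j})_{i,j\in S}|^2$. The mixture $\sum\pi_a\Pi_{y\setminus a}$ has the same description with $S\setminus\{1\}$ in place of $S$. The two agree unless $x_1\le\tau$, so the difference in (ii) is at most $2\alpha$. ∎

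The following representation is due to Kieburg and Kösters [20] when $\beta=2$, and goes back to Kostlan [21] for the complex Ginibre ensemble. Related comparisons of eigenvalues with the QR decomposition appear in [11, 1].

**Proposition 1.** *For every bounded measurable function $\varphi$ of the spectrum, $\mathrm E\varphi(M)=\mathrm E\,\Pi_x(\varphi)$.*

**Proof.** It suffices to show that
$$\mathrm E\varphi(M)=C\int H(y)\,\nu_y(\varphi)\,dy\tag{9}$$
with $C$ independent of $\varphi$. Indeed, the integral equals $n!\,\mathrm E\,\Pi_x(\varphi)$ by symmetry, and the choice $\varphi=1$ determines $C$.

For $\beta=2$, the Schur decomposition shows that the eigenvalues have a density proportional to $|\Delta(\lambda)|^2\int p(\mathrm{diag}(\lambda)+E)\,dE$. The integral depends only on the $|\lambda_a|$, which gives (9).

For $\beta=1$, consider flags with successive dimensions $2,4,6,\ldots$ ending at $n$. Let $c(\lambda)\ge1$ be the number of such flags that are invariant under a matrix with simple spectrum $\lambda$. Each of them gives a decomposition $M=O(B+E)O^\top$. Here, $O$ is orthogonal, $E$ is strictly block upper triangular, and $B$ is block diagonal with $2\times2$ blocks, followed by one $1\times1$ block if $n$ is odd. The Jacobian is the product of the $|\lambda_a-\lambda_b|$ over eigenvalues in different blocks (see [13]).

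The function $\int p(B+E)\,dE$ is bi-invariant in each block. We apply formula (11) of Section 3 to each $2\times2$ block, and write the $1\times1$ block as $\pm e^{y_n}$. Then $\mathrm E[(c\varphi)(M)]$ is a constant times the integral of $H(y)\nu'_y(c\varphi)$, where $\nu_y'$ is the part of $\nu_y$ whose matched pairs are blocks of the ordered partition $\{1,2\},\{3,4\},\ldots$.

Since $H$ is symmetric, we may average over all ordered partitions with these block sizes. A given matching is compatible with exactly $c(\lambda)$ of them. More precisely, the unweighted integral over invariant flags counts each matrix $c(\lambda)$ times, so that
$$\mathrm E[(c\varphi)(M)]=C'\int H(y)\,\nu'_y(\varphi)\,dy=C\int H(y)\,\nu_y(c\varphi)\,dy ,$$
where the factor $c$ on the right is produced by the averaging. Replacing $\varphi$ by $\varphi/c$ gives (9). ∎

We can now discard the coordinates of $x$ that lie far from a given annulus.

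**Theorem 2.** *Let $1\le p\le q\le n$ and $|\varphi|\le1$. Suppose that $\varphi$ depends only on the points with $\tau_-<\log|z|<\tau_+$, where $\tau_+=\infty$ is allowed. Then*
$$\bigl|\mathrm E\varphi(M)-\mathrm E\,\Pi_{(x_p,\ldots,x_q)}(\varphi)\bigr|\le2n^4\Bigl\{\mathbf 1(p>1)\Pr(x_p\le\tau_+)^{1/2}+\Pr(x_q\ge\tau_-)^{1/2}\Bigr\}.\tag{10}$$

**Proof.** By Lemma 1 (ii) and Jensen's inequality, deleting the first coordinate of an admissible vector changes $\mathrm E\,\Pi_x(\varphi)$ by at most $2n^3\Pr(x_1\le\tau_+)^{1/2}$. Starting from Proposition 1, we delete $x_1,\ldots,x_{p-1}$ in turn. For $i<p$, we have $\Pr(x_i\le\tau_+)\le\Pr(x_p\le\tau_+)$.

The measure $\Pi_{-y}$ is the image of $\Pi_y$ under $z\mapsto1/z$, because this map multiplies $|\Delta|$ by a factor depending only on $y$. Applying the same argument to $(-x_n,\ldots,-x_p)$, we delete $x_n,\ldots,x_{q+1}$. ∎

## 3. The case of $n=2$

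Let $F\ge0$ be a bi-invariant function of a real $2\times2$ matrix, and set
$$F^\flat(y)=\int_{\mathbb R}F\begin{pmatrix}e^{y_1}&t\\0&e^{y_2}\end{pmatrix}dt .$$
We show by explicit coordinates that, for every function $\varphi\geq0$ of the spectrum,
$$\int\varphi(B)F(B)\,dB=2\pi\int_{\mathbb R^2}e^{y_1+y_2}F^\flat(y)\,\nu_y(\varphi)\,dy .\tag{11}$$
The kernel $P_d$ that appears is the one in the elliptic term of Selberg's trace formula [31].

A matrix with distinct real eigenvalues $\lambda_1,\lambda_2$ is conjugate to an upper triangular matrix by a rotation with angle in $[0,\pi)$, in two ways. The Jacobian is $|\lambda_1-\lambda_2|$. These matrices therefore contribute
$$\frac\pi2\iint\varphi\,|\lambda_1-\lambda_2|\,F^\flat(\log|\lambda_1|,\log|\lambda_2|)\,d\lambda_1d\lambda_2,$$
which is the unmatched part of the right side of (11).

For the other matrices, write
$$B=\begin{pmatrix}a+h_1&h_2-b\\h_2+b&a-h_1\end{pmatrix},\qquad dB=4\,da\,db\,dh_1dh_2 .$$
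The eigenvalues are $z=a+\mathrm iv$ and $\bar z$, where $v=(b^2-|h|^2)^{1/2}$. Since $\mathrm{tr}\,BB^\top=2\det B+4|h|^2$, the value of $F$ depends only on $|z|$ and $|h|$. Changing the variable from $b$ to $v$, we find that the density of $z$ in the upper half-plane is
$$8\iint\frac{v}{\sqrt{v^2+|h|^2}}\,F\,dh_1dh_2=8\iint\frac{v^2}{v^2+h_1^2}\,F\,dh_1dh_2 .$$
The equality follows by averaging the second integrand over the circles $|h|=\text{const}$.

Put $z=e^{u+\mathrm i\theta}$, $h_1=e^u\sinh d$ and $h_2=t/2$, with $d,t\in\mathbb R$. The triangular matrix with diagonal $(e^{u+d},e^{u-d})$ and corner entry $t$ has the same determinant and the same $h$ as $B$. Hence, the density of $z$ equals
$$4e^u\sin\theta\int_{\mathbb R}F^\flat(u+d,u-d)\,P_{|d|}(\theta)\,dd .$$
The area element is $e^{2u}du\,d\theta$, and we have $dy=2\,du\,dd$ and $|\Delta|=2e^u\sin\theta$. This gives the matched part of (11).

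**Example 1.** The matched part of $\nu_y$ has mass $e^{u-|d|}=\min(e^{y_1},e^{y_2})$. Therefore, the probability that $M$ has non-real eigenvalues is $\Pr(x_1<x_2)$. For the $2\times2$ real Ginibre matrix, this is $\Pr(\chi^2_2<\chi_1^2)=1-1/\sqrt2$ with independent chi-square variables, in agreement with [13].

## 4. The triangular factor for large $n$

In this section, $M=U(T+\vartheta\Xi)V$, where $0<\vartheta\le1/n$, and $\Xi$ is independent of $U,V$ and uniform in the unit ball of the operator norm. Then $M$ has a bi-invariant density, and its singular values are positive and within $1/n$ of the $s_j$. We condition on them in the estimates below. No constant depends on $\vartheta$.

An event is *overwhelming* if its probability is $1-O(n^{-D})$ for every $D$. We write $X=O_\prec(a_n)$ if $|X|\le n^{\varepsilon'}a_n$ is overwhelming for every $\varepsilon'>0$. Set
$$L=4N\eta,\qquad I=\{i\ge1:|i-1-k|\le L\}=\{p,\ldots,q\}.$$

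Let $W_1=M^*M$, and let $W_{i+1}$ be the Schur complement of the $(1,1)$ entry of $W_i$. Then $W_i$ has size $m=n-i+1$, and $R_{ii}^2=(W_i)_{11}$. Let $\mathcal F_i$ be generated by the spectra of $W_1,\ldots,W_i$. It determines $R_{jj}^2=\det W_j/\det W_{j+1}$ for $j<i$. Given $\mathcal F_i$, the law of $W_i$ is invariant under orthogonal (or unitary) conjugation.

The leading order of the next lemma corresponds to Newman's formula for Lyapunov exponents [26]. We need an error smaller than $n^{-1/2}$, and we obtain it by the method of characteristics.

**Lemma 2.** *With overwhelming probability, for all $i\in I$,*
$$\frac{\mathrm{tr}\,W_i}{m\,r_n^2}=1-\frac{i-1-k}N+O\Bigl(\frac{L^2}{n^2}\Bigr),\qquad\frac{\mathrm{tr}\,W_i^2}{(\mathrm{tr}\,W_i)^2}-\frac1m=\frac1N\Bigl\{1+O\Bigl(\frac Ln\Bigr)\Bigr\}.\tag{12}$$

**Proof.** Fix $t^*>\lim t_n$, and consider $0\le t\le t^*$ and $i\le\kappa(t^*)+1$. The limit of $\kappa(t^*)/n$ is less than $\mu((0,\infty))$, and $W_1-(0\oplus W_i)$ is positive semi-definite of rank $i-1$. Hence, $\|W_i\|$ is bounded, and $W_i$ has at least $c_0n$ eigenvalues larger than $c_0$, for some $c_0>0$.

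Set $Y=W_i(1+tW_i)^{-1}$, $g_i(t)=\mathrm{tr}\,Y$ and $h_i(t)=\mathrm{tr}\,Y^2=-g_i'(t)$. Then $g_i\asymp n$ and $h_i,h_i'=O(n)$. The inverse of a Schur complement is a corner of the inverse, and $Y^{-1}=W_i^{-1}+t$. Thus, the Schur complement of $Y$ is $W_{i+1}(1+tW_{i+1})^{-1}$, and
$$g_i(t)-g_{i+1}(t)=\frac{(Y^2)_{11}}{Y_{11}}=\frac{h_i(t)}{g_i(t)}+\zeta_i(t)+O_\prec(1/n).\tag{13}$$
Here, $\zeta_i(t)$ is the linear term in the expansion of the ratio around the conditional means $h_i/m$ and $g_i/m$. By concentration on the sphere, it is conditionally centered and sub-Gaussian with variance proxy $O(1/n)$.

Since $\kappa'\asymp n$ on $[0,t^*]$, we can define a function $\psi$ by $\psi(\kappa(t))=g(t)$. It satisfies $\psi\asymp n$, $\psi'=O(1)$ and $\psi''=O(1/n)$. Fix an integer $0\le j\le\kappa(t^*)$. For $1\le i\le j+1$, put
$$u_i=\frac{j+1-i}{\psi(j)},\qquad e_i=g_i(u_i)-\psi(j).$$
We have $\kappa(u_1)=j$, so $e_1=O(1)$. By (13) at $t=u_{i+1}$ and Taylor's formula,
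$$e_{i+1}-e_i=h_i(u_i)\Bigl\{\frac1{\psi(j)}-\frac1{g_i(u_i)}\Bigr\}-\zeta_i(u_{i+1})+O_\prec(1/n).$$
The first term is $O(|e_i|/n)$. The partial sums of the second are $O_\prec(1)$ by Azuma's inequality. The discrete Gronwall inequality gives $e_{j+1}=O_\prec(1)$. As $u_{j+1}=0$, this means that
$$\mathrm{tr}\,W_{j+1}=\psi(j)+O_\prec(1).\tag{14}$$
By (1), the function $\psi(j)/(n-j)$ has the value $r_n^2$ and the logarithmic derivative $-1/N$ at $j=k$. Since $L$ is at least of order $n^{1/2+\varepsilon}$, the first formula in (12) follows.

The ratio $\mathrm{tr}\,W_i^2/\mathrm{tr}\,W_i$ changes by $O(1/n)$ at each step, by interlacing. We average (13) at $t=0$ over $\lceil\sqrt n\rceil$ consecutive indices and use (14). This gives
$$\mathrm{tr}\,W_i^2/\mathrm{tr}\,W_i=-\psi'(i-1)+O_\prec(n^{-1/2}).$$
Since $-\psi'(k)/\psi(k)-1/(n-k)=1/N$, the second formula follows. ∎

The proof of the following lemma is given in Appendix A. We denote the standard normal density by $\phi$.

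**Lemma 3.** *Let $w_1,\ldots,w_m$ be uniformly bounded real numbers with mean $\bar w$ and with variance $v$ bounded away from zero. Let $e$ be uniform on the real or complex unit sphere in dimension $m$, and set $\varsigma^2=2v/(\beta m)$. For $|\xi|\le2\log m$, the density of $(\sum w_j|e_j|^2-\bar w)/\varsigma$ is*
$$\phi(\xi)\bigl\{1+O\bigl((1+|\xi|^3)m^{-1/2}\bigr)\bigr\}.$$

**Proof of Theorem 1.** Let $x$ be the logarithmic QR diagonal of either $M/r_n$ or $G/\sqrt N$. For $i\in I$, set
$$\xi_i=\sqrt{\frac{\beta N}2}\Bigl(e^{2x_i}-1+\frac{i-1-k}N\Bigr),\qquad\delta=\frac{L^2}{n^{3/2}} .$$
Note that $n^{-1/2}\le L/n\le\delta=O(n^{-3/10})$ for large $n$.

For $M/r_n$, let $\mathcal G_i\in\mathcal F_i$ be the event (12). On this event, Lemma 3 shows that the conditional density of $\xi_i$ given $\mathcal F_i$ is
$$\phi(\xi)\bigl\{1+O\bigl(\delta(1+|\xi|^3)\bigr)\bigr\},\qquad|\xi|\le\log n .\tag{15}$$
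By concentration on the sphere, the conditional probability of $|\xi_i|>\log n$ on $\mathcal G_i$ is $O(n^{-D})$ for every $D$.

For $G/\sqrt N$, the variables $\beta Ne^{2x_i}$ are independent chi-square variables with $\beta(\lceil k+N\rceil-i+1)$ degrees of freedom. By Stirling's formula, the density $q_i$ of $\xi_i$ also satisfies (15), and the same tail bound holds.

For $M/r_n$, set $\tilde\xi_i=\xi_i$ if $\mathcal G_i$ holds and $|\xi_i|\le\log n$. Otherwise, let $\tilde\xi_i$ be an independent sample from $q_i$. With overwhelming probability, $\tilde\xi_i=\xi_i$ for all $i\in I$.

By (15), the conditional density $\tilde q_i$ of $\tilde\xi_i$, given $\mathcal F_i$ and the earlier samples, always satisfies
$$\int\tilde q_i^{\,2}/q_i=1+\int(\tilde q_i-q_i)^2/q_i\le1+C\delta^2 .$$
By convexity, the same bound holds if we condition only on the earlier $\tilde\xi_j$. Let $\Lambda$ be the density of $(\tilde\xi_i)_{i\in I}$ with respect to $\mathsf Q=\bigotimes_{i\in I}q_i$. Integrating one coordinate at a time, we obtain
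$$\mathrm E_{\mathsf Q}(\Lambda-1)^2\le(1+C\delta^2)^{|I|}-1\le CL\delta^2\le Cn^2\eta^5 .\tag{16}$$

Next, we apply Theorem 2 to both matrices, with $\tau_-=-\eta$ and $\tau_+=\eta$. When $r_n=\bar r_n$, we have $k=0$ and $p=1$, so we may take $\tau_+=\infty$. With overwhelming probability,
$$e^{2x_q}=1-4\eta+o(\eta)<e^{-2\eta},\qquad\text{and}\qquad e^{2x_p}=1+4\eta+o(\eta)>e^{2\eta}\ \text{ if }p>1 .$$
Hence, the right side of (10) is $O(n^{-D})$ for every $D$. Up to $O(n^{-D})\sup|\varphi|$, the difference $\mathrm E\varphi(M/r_n)-\mathrm E\varphi(G/\sqrt N)$ therefore equals
$$\mathrm E_{\mathsf Q}\bigl[(\Lambda-1)\,\Pi_{(x_p,\ldots,x_q)}(\varphi)\bigr].$$
Since $\Pi$ is a probability kernel, (16) bounds this by $Cn\eta^{5/2}\{\mathrm E_{\mathsf Q}\Pi_{(x_p,\ldots,x_q)}(\varphi^2)\}^{1/2}$. Applying Theorem 2 to $G/\sqrt N$ and $\varphi^2$, we obtain (2) with $M$ in place of $A$.

Finally, let $\vartheta\to0$. Since $\Omega$ is open, the configuration of eigenvalues in $\Omega$ depends continuously on the matrix in the vague topology. Thus, (2) holds for bounded continuous $\varphi$. A bounded measurable $\varphi$ is an $L^2$ limit, under both laws, of continuous functions with the same bound. This proves (2). The last assertion follows by taking indicator functions, and by enlarging $\eta$ to $n^{-9/20}$ if it is smaller. ∎

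**Proof of Corollaries 1 and 2.** For Corollary 1, take $\eta=n^{-1/2+\varepsilon/5}$ with $\varepsilon$ small, and let $\varphi$ be the sum in the statement. For large $n$, it depends only on the points in $\Omega$, and it is $O(n^l)$ for both matrices. By the local circular law [7], the number of eigenvalues of $G$ within a bounded distance of $\sqrt N\omega$ is $O_\prec(1)$. Hence, $\mathrm E\varphi(G/\sqrt N)^2=O(n^\varepsilon)$, and (2) gives the claim.

For $G/\sqrt N$, the limits in Corollary 2 are theorems of Rider [28] and Rider and Sinclair [29] for the spectral radius, of Cipolloni, Erdős, Schröder and Xu [9] for the real part, and of [29, 27] for the largest real eigenvalue. Replacing the size $\lceil N\rceil$ by $N$ in the normalization does not affect them. For $\eta=n^{-9/20}$ and large $n$, each of the events is determined by the eigenvalues in $\{\log|z|>-\eta\}$, so Theorem 1 applies. ∎

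**Example 2.** Let $T$ be a projection of rank $j$, with $j/n$ converging to a point of $(0,1)$. The non-zero eigenvalues of $A$ are those of a $j\times j$ truncation of a Haar matrix. Corollary 2 holds with $\bar r_n^2=j/n$ and $N=nj/(n-j)$.

**Example 3.** Let $A$ be the sum of $d\ge2$ independent Haar orthogonal or unitary matrices. Its law is bi-invariant, $\|A\|\le d$, and the empirical distribution of its singular values converges in probability. Thus, our results apply conditionally on the singular values. Traces of non-trivial words in Haar matrices are bounded in probability [24, 25]. Hence, $n^{-1}\sum s_j^2=d$ and $n^{-1}\sum s_j^4=2d^2-d$, up to errors of order $1/n$ in probability. Corollary 2 therefore holds with $\bar r_n$ replaced by $\sqrt d$ and with $N=nd/(d-1)$.

## Appendix A. Proof of Lemma 3

Write $|e_j|^2=\gamma_j/\Gamma$, where the $\gamma_j$ are independent Gamma variables with shape $\beta/2$ and $\Gamma=\sum\gamma_j$. Set $X=\sum w_j|e_j|^2$ and $y=\bar w+\xi\varsigma$. Then
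$$S=\sum_j(w_j-y)\gamma_j=\Gamma\,(X-y),$$
and $\Gamma$ is independent of $X$. Since $\mathrm E[1/\Gamma]=1/(\beta m/2-1)$, the density of $X$ at almost every $y$ is $\beta m/2-1$ times the density of $S$ at zero.

The cumulant generating function of $S$ is $\Psi(\theta)=-\frac\beta2\sum\log\{1-\theta(w_j-y)\}$. It satisfies
$$\Psi'(0)=-\frac{\beta m}2\xi\varsigma,\qquad\Psi''(0)=\frac{\beta m}2(v+\xi^2\varsigma^2),$$
and $\Psi'''=O(m)$ near zero. Hence, $\Psi'$ vanishes at some $\theta=O(|\xi|m^{-1/2})$, where
$$\Psi(\theta)=-\frac{\xi^2}2+O(|\xi|^3m^{-1/2}),\qquad\Psi''(\theta)=\frac{\beta mv}2\bigl\{1+O(|\xi|m^{-1/2})\bigr\}.$$
The density of $S$ at zero is $e^{\Psi(\theta)}$ times that of the exponentially tilted variable $\sum c_j\gamma_j$, where $c_j=(w_j-y)/\{1-\theta(w_j-y)\}$.

The tilted variable is centered, and the logarithm of its characteristic function is $-\Psi''(\theta)u^2/2+O(m|u|^3)$. A positive proportion of the $c_j$ are bounded away from zero. Hence, the modulus $\prod(1+c_j^2u^2)^{-\beta/4}$ of the characteristic function is at most $(1+cu^2)^{-cm}$ for some $c>0$. By Fourier inversion, the tilted density at zero is $\{2\pi\Psi''(\theta)\}^{-1/2}\{1+O(m^{-1/2})\}$. Multiplying by $\varsigma(\beta m/2-1)e^{\Psi(\theta)}$ gives the claim. ∎

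## References

[1] D. Armentano, G. Chinta, S. Sahi, M. Shub, Random and mean Lyapunov exponents for $\mathrm{GL}_n(\mathbb R)$, arXiv:2206.01091.

[2] Z. Bao, L. Erdős, K. Schnelli, Local single ring theorem on optimal scale, Ann. Probab. 47 (2019).

[3] F. Benaych-Georges, Exponential bounds for the support convergence in the single ring theorem, J. Funct. Anal. 268 (2015).

[4] F. Benaych-Georges, Local single ring theorem, Ann. Probab. 45 (2017).

[5] E. Bogomolny, Asymptotic mean density of sub-unitary ensembles, J. Phys. A 43 (2010).

[6] A. Borodin, C. D. Sinclair, The Ginibre ensemble of real random matrices and its scaling limits, Comm. Math. Phys. 291 (2009).

[7] P. Bourgade, H.-T. Yau, J. Yin, Local circular law for random matrices, and The local circular law II: the edge case, Probab. Theory Related Fields 159 (2014).

[8] G. Cipolloni, L. Erdős, D. Schröder, Edge universality for non-Hermitian random matrices, Probab. Theory Related Fields 179 (2021).

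[9] G. Cipolloni, L. Erdős, D. Schröder, Y. Xu, Directional extremal statistics for Ginibre eigenvalues, J. Math. Phys. 63 (2022).

[10] G. Cipolloni, L. Erdős, Y. Xu, Universality of extremal eigenvalues of large random matrices, arXiv:2312.08325.

[11] J.-P. Dedieu, M. Shub, On random and mean exponents for unitarily invariant probability measures on $\mathrm{GL}_n(\mathbb C)$, Astérisque 287 (2003).

[12] S. Dubova, K. Yang, Bulk universality for complex eigenvalues of real non-symmetric random matrices with iid entries, arXiv:2402.10197.

[13] A. Edelman, The probability that a random real Gaussian matrix has $k$ real eigenvalues, related distributions, and the circular law, J. Multivariate Anal. 60 (1997).

[14] J. Feinberg, A. Zee, Non-Gaussian non-Hermitian random matrix theory: phase transition and addition formalism, Nuclear Phys. B 501 (1997).

[15] J. Ginibre, Statistical ensembles of complex, quaternion, and real matrices, J. Math. Phys. 6 (1965).

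[16] A. Guionnet, M. Krishnapur, O. Zeitouni, The single ring theorem, Ann. of Math. 174 (2011).

[17] A. Guionnet, O. Zeitouni, Support convergence in the single ring theorem, Probab. Theory Related Fields 154 (2012).

[18] U. Haagerup, F. Larsen, Brown's spectral distribution measure for $R$-diagonal elements in finite von Neumann algebras, J. Funct. Anal. 176 (2000).

[19] B. A. Khoruzhenko, H.-J. Sommers, K. Życzkowski, Truncations of random orthogonal matrices, Phys. Rev. E 82 (2010).

[20] M. Kieburg, H. Kösters, Exact relation between singular value and eigenvalue statistics, Random Matrices Theory Appl. 5 (2016).

[21] E. Kostlan, On the spectra of Gaussian matrices, Linear Algebra Appl. 162–164 (1992).

[22] D.-Z. Liu, Y. Wang, Universality for products of random matrices I: Ginibre and truncated unitary cases, Int. Math. Res. Not. (2016).

[23] A. Maltsev, M. Osman, Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries, arXiv:2310.11429.

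[24] J. A. Mingo, M. Popa, Real second order freeness and Haar orthogonal matrices, J. Math. Phys. 54 (2013).

[25] J. A. Mingo, P. Śniady, R. Speicher, Second order freeness and fluctuations of random matrices II. Unitary random matrices, Adv. Math. 209 (2007).

[26] C. M. Newman, The distribution of Lyapunov exponents: exact results for random matrices, Comm. Math. Phys. 103 (1986).

[27] M. Poplavskyi, R. Tribe, O. Zaboronski, On the distribution of the largest real eigenvalue for the real Ginibre ensemble, Ann. Appl. Probab. 27 (2017).

[28] B. Rider, A limit theorem at the edge of a non-Hermitian random matrix ensemble, J. Phys. A 36 (2003).

[29] B. Rider, C. D. Sinclair, Extremal laws for the real Ginibre ensemble, Ann. Appl. Probab. 24 (2014).

[30] M. Rudelson, R. Vershynin, Invertibility of random matrices: unitary and orthogonal perturbations, J. Amer. Math. Soc. 27 (2014).

[31] A. Selberg, Harmonic analysis and discontinuous groups in weakly symmetric Riemannian spaces with applications to Dirichlet series, J. Indian Math. Soc. 20 (1956).

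[32] N. Takayama, L. Jiu, S. Kuriki, Y. Zhang, Computation of the expected Euler characteristic for the largest eigenvalue of a real non-central Wishart matrix, J. Multivariate Anal. 179 (2020), arXiv:1903.10099.

[33] Y. Wei, Y. V. Fyodorov, On the mean density of complex eigenvalues for an ensemble of random matrices with prescribed singular values, J. Phys. A 41 (2008).
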